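\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\grad}{grad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Periodic quasilinear Schr\"odinger equations in the energy space]
{On the Cauchy problem in the energy space for periodic quasilinear
Schr\"odinger and Euler--Korteweg equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions in the energy space $H^1(\T)$ for Hamiltonian
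quasilinear Schr\"odinger equations whose energy is quadratic in the gradient.
Every datum, of any size, has a solution which is continuous in $H^1(\T)$ and
conserves the energy. For a dense $G_\delta$ set of data the solution is unique
and depends continuously on the datum. In particular, the periodic
Euler--Korteweg system with arbitrary capillarity has global finite energy
solutions whenever the energy keeps the density away from zero and infinity.
The proof combines a periodic gauge transformation with multi-linear estimates
on frequency dependent time intervals.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{s:intro}
This paper concerns the periodic initial value problem
\begin{equation}\label{eq:main}
\begin{split}
i\partial_tu&=H'(u),\qquad
H(u)=\int_\T \tfrac12 g_u(u_x,u_x)+V(u)\,dx,\\
u(0)&=u_0\in H^1(\T,\Omega).
\end{split}
\end{equation}
Here $\T=\R/2\pi\Z$, the set $\Omega\subset\C$ is open, $g$ is a smooth
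Riemannian metric on $\Omega$, $V\in C^\infty(\Omega,\R)$, and $H'$ is the
gradient for the real $L^2$ scalar product. We ask whether \eqref{eq:main} can
be solved for every datum of finite energy.

Two models motivate the question. The first is the equation
\begin{equation}\label{eq:qls}
iu_t+u_{xx}+u\,h'(|u|^2)\,\partial_x^2h(|u|^2)+f'(|u|^2)u=0
\end{equation}
from plasma physics and the theory of superfluid films. It corresponds to
$\Omega=\C$, $g=|du|^2+\frac12(d\,h(|u|^2))^2$ and $V=-\frac12f(|u|^2)$. The
second is the Euler--Korteweg system
\begin{equation}\label{eq:ek}
\begin{split}
\rho_t+(\rho w)_x&=0,\\
w_t+\big(\tfrac12w^2+e'(\rho)\big)_x
&=\big((\kappa(\rho)\rho_x)_x-\tfrac12\kappa'(\rho)\rho_x^2\big)_x
\end{split}
\end{equation}
with capillarity $\kappa>0$ and energy
$E=\int\frac12\rho w^2+\frac12\kappa(\rho)\rho_x^2+e(\rho)\,dx$. With
$u=\sqrt{2\rho}\exp(i\varphi)$ and $w=\varphi_x$ it corresponds to
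$\Omega=\C\setminus\{0\}$, $g=\kappa\,d\rho^2+\rho\,d\varphi^2$ and $V=e(\rho)$.

On the real line, local well-posedness for regular data is known from
\cite{KPV,CJS} and, for \eqref{eq:ek}, from Benzoni-Gavage, Danchin and
Descombes \cite{BDD}, whose assumption amounts to $s>\frac52$ derivatives of
$u$. The lowest regularity we know of was reached by Ifrim and Tataru
\cite{IT}, who treat cubic nonlinearities and small data in $H^s(\R)$, $s>1$.
On the circle, see Feola and Iandoli \cite{FI} for regular data and Berti,
Maspero and Murgante \cite{BMM} for \eqref{eq:ek} with $s>\frac52$. If $\det g$
is constant and $V=0$, then \eqref{eq:main} is the Schr\"odinger map flow,
studied on the circle in \cite{RRS,WZ}.

Colin, Jeanjean and Squassina \cite{CJS} leave open the Cauchy problem for
\eqref{eq:qls} in the energy space. For \eqref{eq:ek}, finite energy weak
solutions are known in the quantum case $\kappa=c/\rho$, which reduces to a
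semilinear equation \cite{AM}; the extension to general $\kappa$ is named as a
goal in \cite{Au}. In higher dimensions there are solutions obtained by convex
integration \cite{DFM}, and there are solutions in a relaxed,
energy-variational sense \cite{ELS}.

The obstacle is that $H'(u)$ is quadratic in $u_x$. To pass to the limit in a
sequence of approximations one needs strong convergence of $u_x$. The energy
gives only weak convergence, and on the circle no local smoothing is available
to improve it. We obtain strong convergence by bounding the transfer of energy
to high frequencies. For dyadic $K,N$ let
\[
[f]_N=\max_{1\le K\le N}(K/N)^{1/3}\|P_{\ge K}f\|_{L^2}.
\]
A bounded subset of $L^2(\T)$ is relatively compact if and only if
$[f]_N\to0$ uniformly on it as $N\to\infty$.

By a \emph{solution} on an interval $J$ we mean a function
$u\in C(J,H^1(\T,\Omega))$ which satisfies \eqref{eq:main} in $H^{-1}(\T)$ and
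for which $H(u(t))$ is constant.

\begin{theorem}\label{thm:main}
Let $\mathcal C\subset\Omega$ be compact and $R>0$. There are $T,C>0$ such that
the following holds for all $u_0\in H^1(\T)$ with $u_0(\T)\subset\mathcal C$
and $\|\partial_xu_0\|_{L^2}\le R$.
\begin{enumerate}
\item There is a solution $u$ of \eqref{eq:main} on $[-T,T]$ with
\begin{equation}\label{eq:tail}
[\partial_xu(t)]_N\le C\big([\partial_xu_0]_N+N^{-1/3}\big)
\quad\text{for all $N$ and $|t|\le T$.}
\end{equation}
\item If smooth data $u_0^{(n)}$ converge to $u_0$ in $H^1$, then for large $n$
they have smooth solutions on $[-T,T]$. These form a relatively compact subset
of $C([-T,T],H^1)$, and every subsequential limit is a solution as in (1).
\item The solution extends to an interval $(T_-,T_+)$ such that $T_+=\infty$ or
$u([0,T_+)\times\T)$ is not relatively compact in $\Omega$, and likewise for $T_-$.
\end{enumerate}
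\end{theorem}

\begin{theorem}\label{thm:generic}
Let $\mathcal U\subset H^1(\T,\Omega)$ be open and let $J\ni0$ be an interval.
Assume that each datum in $\mathcal U$ has a solution on $J$, which is smooth
if the datum is smooth. Then for all $u_0$ in a dense $G_\delta$ subset of
$\mathcal U$ the solution $u$ is unique, and any solutions $u^{(n)}$ on $J$
with $u^{(n)}(0)\to u_0$ in $H^1$ converge to $u$ in $H^1$, locally uniformly
in time.
\end{theorem}

By Theorem \ref{thm:main} the assumption holds near every datum with a short
interval $J$. In the next two results it holds with $J=\R$.

\begin{corollary}\label{cor:qls}
Let $h,f\in C^\infty([0,\infty),\R)$ and $f(s)\le C(1+s^q)$. Suppose that
$1\le q<3$, or that $h(s)=s$ and $1\le q<4$. Then \eqref{eq:qls} has a solution
$u\in C(\R,H^1(\T))$ for every $u_0\in H^1(\T)$.
\end{corollary}

\begin{corollary}\label{cor:ek}
Let $\kappa>0$ and $e\ge0$ be smooth on $(0,\infty)$. Let $\rho_0\in H^1(\T)$
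be positive with mean $m$, and let $w_0\in L^2(\T)$ have mean zero. If
\begin{equation}\label{eq:threshold}
E(\rho_0,w_0)<2\min\Big\{\int_0^m\sqrt{2\kappa e}\,d\rho,\
\int_m^\infty\sqrt{2\kappa e}\,d\rho\Big\},
\end{equation}
then \eqref{eq:ek} has a distributional solution
$(\rho,w)\in C(\R,H^1\times L^2)$ with these data. It conserves mass and
energy, and $\rho$ and $1/\rho$ are bounded.
\end{corollary}

The condition on the mean of $w_0$ is the usual Galilean normalization. Adding
an affine function to $e$ does not change \eqref{eq:ek}. Hence, if $e$ is
strictly convex, the corollary covers a neighborhood of each rest state for
every capillarity. If $\kappa=\rho^{-a}$ and $e=1+\rho^b$ with $a\ge2$ and
$b\ge a-2$, it covers data of any size. We do not prove uniqueness for
\emph{every} datum in $H^1$, and we do not treat vacuum or the real line.

Our starting point is Herr's treatment of the periodic derivative NLS
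\cite{He}. He builds the gauge transformation of Hayashi and Ozawa \cite{HO}
from a periodic primitive with mean zero, removes the leftover mean by a
translation, and handles the surviving derivative term by a resonance identity.
We apply this construction both to the phase of $u_x$ and to the space variable.
The outcome is an equation with constant dispersion and a transport term
$Wv_x$, where $W_x$ is essentially $\Real(cv^2)$.

It matters that $W_x$ contains no term $|v|^2$. The energy flux caused by $W$
is then an interaction of four waves with $\xi_1+\xi_2+\xi_3\approx\xi_4$. If
they split into two pairs with different velocities, a bilinear estimate
applies twice. Otherwise the frequencies are close to $(\xi,\xi,\xi,3\xi)$ or,
up to order, to $(\xi,\xi,-\xi,\xi)$. Then
$\xi_1^2+\xi_2^2+\xi_3^2-\xi_4^2$ is close to $-6\xi^2$ or $2\xi^2$, and we can
integrate by parts in time.

Several other tools are borrowed. Frames for $u_x$ are used as in
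\cite{CSU,RRS}, and changes of variables that make the dispersion constant
appear in \cite{BHM}. Frequency dependent time intervals go back to
\cite{BGT,KTz} and, for a priori bounds, to \cite{CCT,KTa}. The bilinear
estimate is a short time version of \cite{OT}, and $[f]_N$ is a frequency
envelope in the sense of \cite{Tao}. Theorem \ref{thm:generic} combines the
relative energy method \cite{GLT} with a category argument of a type going back
to Orlicz \cite{Or}.

Section \ref{s:gauge} derives the gauge equivalent equation. Sections
\ref{s:lin} and \ref{s:multi} contain the linear and multi-linear estimates,
and Section \ref{s:apriori} the a priori bound. The main results are proved in
Section \ref{s:proof}. Two standard energy arguments are placed in the
appendices.

\subsection*{Notation}
The letters $K,M,N$ denote elements of $\{1,2,4,\dots\}$. The \emph{spectrum}
of a function is the support of its spatial Fourier transform. For $\lambda>1$,
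$P_{\ge\lambda}$ is the projection to $|\xi|\ge\lambda$, and for $\lambda\le1$
it is the identity. We put $P_{<\lambda}=1-P_{\ge\lambda}$,
$P_N=P_{\ge N}-P_{\ge2N}$ and $D=-i\partial_x$. We write $\mu(f)$ for the mean
of $f$, and $\I(f)$ for the primitive of $f-\mu(f)$ with mean zero. Finally,
$\langle f_1,f_2\rangle=\Real\int f_1\overline{f_2}$, the symbol $f^\pm$ stands
for $f$ or $\overline f$, and $L^p_TX=L^p([0,T],X)$.

\section{The gauge transformation}\label{s:gauge}
In Sections \ref{s:gauge}--\ref{s:apriori}, $u$ is a smooth solution on a time
interval starting at $0$, with values in a compact set $\mathcal C\subset\Omega$
and $\|u_x(t)\|_{L^2}\le R$. Implicit constants depend only on
$g,V,\mathcal C,R$.

Let $\nabla$ be the Levi-Civita connection of $g$, let $\mathsf J$ be its
rotation by $\pi/2$, let $G$ be its matrix, and put $r=(\det G)^{1/4}$. Since
$H'(u)=G(\grad V-\nabla_xu_x)$ and $iG=r^2\mathsf J$, the equation reads
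\begin{equation}\label{eq:geo}
u_t=r^2\mathsf J\nabla_xu_x+Y(u),\qquad Y=-r^2\mathsf J\grad V.
\end{equation}
We identify tangent vectors with complex numbers by means of a fixed positive
orthonormal frame on $\Omega$. Then $\mathsf J$ becomes $i$, and the covariant
derivative in the direction $X$ is the ordinary one plus $i\Real(\Gamma X)$,
for some smooth $\Gamma$. Let $z$ and $\dot u$ correspond to $u_x$ and $u_t$.
With the Gauss curvature $k$,
\[
\nabla_tz=\nabla_x\dot u,\qquad [\nabla_t,\nabla_x]=ik\Imag(\overline z\dot u).
\]
Write $dr(X)=\Real(\gamma X)$. The covariant derivative of the complex linear
form $\gamma$ is $\nabla_X\gamma=pX+q\overline X$, and $q$ is real because the
Hessian of $r$ is symmetric. By $\mathcal P_j$ we denote any polynomial of
degree at most $j$ in $z,\overline z$ whose coefficients are smooth functions
of $u$. Put
\[
\zeta=\gamma z,\qquad\sigma=-\Imag\zeta,\qquad
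\partial_1=r\partial_x,\qquad\partial_0=\partial_t+\sigma\partial_1,
\]
and let $\nabla_1,\nabla_0$ be the covariant derivatives along
$\partial_1,\partial_0$. Then
\[
\partial_1r=r\Real\zeta,\qquad \dot u=ir\nabla_1z+Y,\qquad
\partial_1\zeta=\gamma\nabla_1z+r(pz^2+q|z|^2).
\]
Since $r_t=\Real(\gamma\dot u)$ and $q$ is real, we find
\begin{equation}\label{eq:omega}
[\partial_0,\partial_1]=-\omega\partial_1,\qquad
\omega:=\partial_1\sigma-\frac{r_t}{r}=-r\Imag(pz^2)-\frac{dr(Y)}{r}.
\end{equation}
The identity $\nabla_tz=\nabla_x\dot u$ becomes
\begin{equation}\label{eq:z}
\nabla_0z=i(\nabla_1^2z+\zeta\nabla_1z)+\nabla_zY.
\end{equation}
To complete the square, define
\begin{gather*}
\Xi=\tfrac12\zeta^2-rpz^2-2rq|z|^2,\qquad
S=\tfrac12r^2k|z|^2+\tfrac12\Real\Xi,\qquad \psi=r^{1/2}z,\\
D_1=\nabla_1+\tfrac i2\Imag\zeta=:\partial_1+i\alpha,\qquad
D_0=\nabla_0+\tfrac i2\Real\partial_1\zeta+iS=:\partial_0+i\beta .
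\end{gather*}
The functions $\alpha=\mathcal P_1$ and $\beta$ are real. We have
$D_1^2\psi=r^{1/2}(\nabla_1+\frac12\zeta)^2z$, so \eqref{eq:z} gives
\[
\nabla_0\psi=iD_1^2\psi+\Big(\frac{\partial_0r}{2r}-\frac i2\partial_1\zeta
-\frac i4\zeta^2\Big)\psi+r^{1/2}\nabla_zY.
\]
As $\partial_0r/r=\partial_1\sigma-\omega+\sigma\Real\zeta$, the bracket has
real part $-\omega/2$. Hence
\begin{equation}\label{eq:psi}
D_0\psi=iD_1^2\psi-\tfrac12\omega\psi
+i\big(S-\tfrac14\Real\zeta^2\big)\psi+r^{1/2}\nabla_zY.
\end{equation}
Next we compute the curvature of $D_0,D_1$. From \eqref{eq:z} and the formulas
for $\dot u$ and $\partial_1\zeta$,
\begin{align*}
\partial_0\zeta&=i\gamma\nabla_1^2z+i\zeta\gamma\nabla_1z
+irz\big(p\nabla_1z-q\overline{\nabla_1z}\big)+\mathcal P_3,\\
\partial_1^2\zeta&=\gamma\nabla_1^2z+3rpz\nabla_1z
+rq\big(2\overline z\nabla_1z+z\overline{\nabla_1z}\big)+\mathcal P_3 .
\end{align*}
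Therefore $\partial_0\zeta-i\partial_1^2\zeta=i\partial_1\Xi+\mathcal P_3$. Also
$rk\Imag(\overline z\dot u)=\partial_1(\frac12r^2k|z|^2)+\mathcal P_3$. Thus
$[D_0,D_1]+\omega D_1=i\mathcal F$, where by the choice of $S$
\begin{equation}\label{eq:curv}
\begin{split}
\mathcal F&=\partial_0\alpha+\omega\alpha-\partial_1\beta\\
&=rk\Imag(\overline z\dot u)+\tfrac12\Imag(\partial_0\zeta-i\partial_1^2\zeta)
+\tfrac12\omega\Imag\zeta-\partial_1S=\mathcal P_3 .
\end{split}
\end{equation}
In particular $\mathcal F$ contains no derivative of $z$.

\begin{definition}\label{def:gauge}
Let $\ell(t)=\frac1{2\pi}\int_0^{2\pi}r^{-1}dx$ and
\[
y=\frac1\ell\int_0^x\frac{dx'}r+y_0(t),\qquad
\tau=\int_0^t\frac{dt'}{\ell^2},\qquad
\theta=\ell\,\I(\alpha)+\theta_0(t),
\]
where $\I$ and $\mu$ are taken with respect to $y\in\T$. The functions
$y_0,\theta_0$ vanish at $t=0$, and their derivatives are determined by
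\[
\mu(\partial_0y)=-2\mu(\alpha)/\ell,\qquad \mu(\beta-\partial_0\theta)=0.
\]
The \emph{gauge transform} of $u$ is $v=e^{i\theta}\psi$, as a function of $(\tau,y)$.
\end{definition}

Note that $\ell\sim1$ and $\|v\|_{L^2}+|\mu(\alpha)|+\|\omega\|_{L^1}\lesssim1$.
A \emph{coefficient} is a finite sum of terms $b(\tau)B(u)e^{ij\theta}$ with
$|b|\lesssim1$, where $j\in\Z$ and $B\in C^\infty(\Omega)$ depend only on $g$
and $V$. Since $u_y=\ell ru_x$ and $\theta_y=\ell(\alpha-\mu(\alpha))$, every
coefficient $c$ satisfies
\begin{equation}\label{eq:coef}
c_y=c'v+c''\overline v+c''',\qquad \|c\|_{H^1}\lesssim1,
\end{equation}
with further coefficients $c',c'',c'''$.

\begin{lemma}\label{lem:gauge}
The gauge transform satisfies
\begin{equation}\label{eq:v}
\begin{gathered}
v_\tau-iv_{yy}=F:=-Wv_y-\tfrac12W_yv+iUv+c_4v+c_5\overline v,\\
W=\I\big(c_0+\Real(c_1v^2)\big),\qquad U=\Real(c_2v^2)+c_3|v|^2+\I(Z).
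\end{gathered}
\end{equation}
Here the $c_j$ are coefficients, and $Z$ is a sum of monomials of degree at
most three in $v,\overline v$ multiplied by coefficients. The functions
$c_0,c_3,Z$ are real, and
\begin{equation}\label{eq:ct}
\|\partial_\tau c_1\|_{H^{-1}}+\|\partial_\tau c_2\|_{H^{-1}}
\lesssim1+\|Z\|_{H^{-1}}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_1=\ell^{-1}\partial_y$. Applying \eqref{eq:omega} to $y$ gives
$\partial_y(\partial_0y)=\omega-\ell_t/\ell$. Since $\partial_0y$ is periodic,
$\ell_t=\ell\mu(\omega)$ and
\begin{equation}\label{eq:d0}
\partial_0=\ell^{-2}\partial_\tau+\big(\I(\omega)-2\mu(\alpha)/\ell\big)\partial_y .
\end{equation}
Conjugation with $e^{i\theta}$ turns $D_1$ into $\partial_1+i\mu(\alpha)$ and
$D_0$ into $\partial_0+i\tilde\beta$, where $\tilde\beta=\beta-\partial_0\theta$.
It leaves $\mathcal F$ unchanged, so
$\partial_1\tilde\beta=\frac d{dt}\mu(\alpha)+\omega\mu(\alpha)-\mathcal F$. As
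$\tilde\beta$ has mean zero,
\[
\ell^2\tilde\beta=-\I(Z),\qquad Z:=\ell^3(\mathcal F-\mu(\alpha)\omega).
\]
Now multiply \eqref{eq:psi} by $\ell^2e^{i\theta}$. The drift in \eqref{eq:d0}
cancels the first order term of $i(\partial_1+i\mu(\alpha))^2$, and we obtain
\eqref{eq:v} with $W=\ell^2\I(\omega)$. The terms containing $\mu(\omega)$ and
$\mu(\alpha)^2$ are included in $c_4$.

Both $c_1$ and $c_2$ have the form $\ell^2B(u)e^{-2i\theta}$. Each of
$\partial_0u$ and $\beta$ is a sum of coefficients times $v_y$, $\overline v_y$
or monomials of degree at most two, and so is bounded in $H^{-1}$. Moreover
$\partial_0\theta=\beta+\ell^{-2}\I(Z)$ and $|\ell_t|\lesssim1$. Multiplication
by an $H^1$ function is bounded on $H^{-1}$, so \eqref{eq:ct} follows from
\eqref{eq:d0} and \eqref{eq:coef}.
\end{proof}

\begin{lemma}\label{lem:equiv}
At corresponding times, $[v]_N\sim[u_x]_N$. Moreover, $\|u\|_{H^3}$ is bounded
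in terms of $\|v\|_{H^2}$.
\end{lemma}

\begin{proof}
If a real linear operator $\mathcal A$ is bounded on $H^s$ and $H^{s+1}$, then
\begin{equation}\label{eq:interp}
\begin{split}
\|P_{\ge N}\mathcal Af\|_{H^s}
&\lesssim\|P_{\ge N}f\|_{H^s}+N^{-1}\|P_{<N}f\|_{H^{s+1}}\\
&\lesssim\sum_{K\le N}\frac KN\|P_{\ge K}f\|_{H^s}.
\end{split}
\end{equation}
For $s=0$ this gives $[\mathcal Af]_N\lesssim[f]_N$. We pass from $u_x$ to $v$,
and back, by multiplication with a matrix bounded in $H^1$ and by a
bi-Lipschitz change of variables. Both are bounded on $L^2$ and $H^1$. For the
second claim, differentiate $u_x=cv+c'\overline v$ twice, using
$\partial_x=(\ell r)^{-1}\partial_y$ and \eqref{eq:coef}.
\end{proof}

\section{Norms and linear estimates}\label{s:lin}
In Sections \ref{s:lin}--\ref{s:apriori} we write $(t,x)$ for $(\tau,y)$ and
consider $v$ on $[0,T]$, $T\le1$. Put
\[
\eps_N=N^{-1/3}+\sup_{0\le t\le T}[v(t)]_N,\qquad \eta_N=T^{1/2}+N^{-1/6}.
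\]
The sequence $\eps_N\lesssim1$ is nonincreasing and $N^{1/3}\eps_N$ is
nondecreasing. In particular
\begin{equation}\label{eq:slow}
\sum_{K\le N}K^{1/2}\eps_K\lesssim N^{1/2}\eps_N .
\end{equation}
We say that $f$ is \emph{controlled in $H^s$} if
$\|P_{\ge N}f\|_{L^\infty_TH^s}\lesssim\eps_N$ for all $N$.

\begin{lemma}\label{lem:control}
\begin{enumerate}
\item We have $\|P_{\ge N}f\|_{H^{-1}}\lesssim N^{-1/2}\|f\|_{L^1}$. Hence a
function bounded in $L^\infty_TL^1$ is controlled in $H^{-1}$.
\item If $f$ is controlled in $H^{-1}$, so is $cf$ for every coefficient $c$.
\item If $f$ is controlled in $L^2$ and
$\|b\|_{L^\infty}+\|b_x\|_{L^1}\lesssim1$ at all times, then $bf$ is controlled
in $L^2$. In particular $Wv$, $cv^\pm$ and $c_x$ are controlled in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $|\hat f|\lesssim\|f\|_{L^1}$, and (2) from
\eqref{eq:interp} with $s=-1$. In (3) we have
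$|\hat b(\xi)|\lesssim(1+|\xi|)^{-1}$. By Bernstein's inequality and
\eqref{eq:slow},
\[
\|P_{\ge N}(bf)\|_{L^2}\lesssim\|P_{\ge N/2}f\|_{L^2}
+\|P_{\ge N/2}b\|_{L^2}\|P_{<N/2}f\|_{L^\infty}\lesssim\eps_N .
\]
For $c_x$ use \eqref{eq:coef}.
\end{proof}

Fix a sufficiently small absolute constant $\delta>0$. Implicit constants may
depend on it, except in expressions $O(\delta K)$.

\begin{definition}
A \emph{wave of order $K$} is a function $w=a(D)v$, where $a$ is independent of
time, $|a|\le1$, and $a(\xi)=0$ for $|\xi|>K/\delta$. It is \emph{high} if also
$a(\xi)=0$ for $|\xi|<\delta K$. Two such waves are \emph{transversal} if the
supports of their multipliers have distance at least $2\delta K$. In that case
one of them is high.

For an interval $I\subset[0,T]$ let
\[
\|w\|_I=\|w\|_{L^\infty(I,L^2)}+\|w_t-iw_{xx}\|_{L^1(I,L^2)}.
\]
Let $\mathcal J_K$ be the partition of $[0,T]$ into consecutive intervals of
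length $1/K$, the last of which may be shorter. With the projection
$\tilde P_K$ to $\delta K\le|\xi|\le K/\delta$, put
\[
d_K^2=\frac1K\sum_{I\in\mathcal J_K}\|\tilde P_Kv\|_I^2,\qquad
A=\sup_K\max_{I\in\mathcal J_K}\|P_{<2K/\delta}v\|_I .
\]
\end{definition}

\begin{lemma}\label{lem:bilinear}
Let $w,w'$ be waves of order $K$. Then
\begin{align}
\|w\|_{L^4_TL^\infty}&\lesssim(K\log2K)^{1/4}A,\label{eq:l4}\\
\|w\|_{L^2_TL^\infty}&\lesssim(K\log2K)^{1/4}d_K
&&\text{if $w$ is high},\label{eq:l2}\\
\||D|^{1/2}(w\overline{w'})\|_{L^2_TL^2}&\lesssim K^{1/2}Ad_K
&&\text{if $w$ or $w'$ is high},\label{eq:half}\\
\|ww'\|_{L^2_TL^2}&\lesssim Ad_K
&&\text{if $w,w'$ are transversal}.\label{eq:trans}
\end{align}
\end{lemma}

\begin{proof}
We claim that for $I\in\mathcal J_K$
\begin{equation}\label{eq:short}
\||D|^{1/2}(w\overline{w'})\|_{L^2(I\times\T)}\lesssim\|w\|_I\|w'\|_I .
\end{equation}
By Duhamel's formula and Minkowski's inequality it suffices to consider free
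solutions, with data $f_1,f_2$ having spectrum in $[-K/\delta,K/\delta]$. For
$n\ne0$, the $n$-th Fourier coefficient of the product has modulus
\[
\Big|\sum_\xi\hat f_1(\xi+n)\overline{\hat f_2(\xi)}\,e^{-2itn\xi}\Big|.
\]
The integral of its square over a period of length $\pi/|n|$ equals
$\frac\pi{|n|}\sum_\xi|\hat f_1(\xi+n)|^2|\hat f_2(\xi)|^2$. Since
$|n|\lesssim K$, boundedly many periods cover $I$. Multiplying by $|n|$ and
summing proves \eqref{eq:short}.

Summation over $I$ gives \eqref{eq:half}. This implies \eqref{eq:trans},
because there $w\overline{w'}$ has spectrum in $|\xi|\ge2\delta K$. Finally, by
the Cauchy--Schwarz inequality,
\[
\|w\|_{L^\infty}^2\lesssim\|w\|_{L^2}^2
+(\log2K)^{1/2}\||D|^{1/2}|w|^2\|_{L^2}.
\]
Thus $\|w\|_{L^4(I,L^\infty)}\lesssim(\log2K)^{1/4}\|w\|_I$. Summing over the at
most $K$ intervals yields \eqref{eq:l4}, and also \eqref{eq:l2} after
H\"older's inequality on each $I$.
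\end{proof}

\begin{lemma}\label{lem:lin}
Suppose $F=F'+F''$, where $F'$ is controlled in $H^{-1}$ and
$\|F''\|_{L^2_TL^1}\lesssim b$. Then
\[
A\lesssim1+b,\qquad\sum_{K\ge N}d_K^2\lesssim(1+b)^2\eta_N^2\eps_N^2 .
\]
\end{lemma}

\begin{proof}
For $|I|\le1/K$ we have
$\|P_{<2K/\delta}F\|_{L^1(I,L^2)}\lesssim K|I|+(K|I|)^{1/2}b$, which bounds $A$.
Next,
\[
\|\tilde P_Kv\|_I\le\inf_{t\in I}\|\tilde P_Kv(t)\|_{L^2}
+2K^{-1/2}\|\tilde P_KF\|_{L^2(I\times\T)}.
\]
On intervals of full length we bound the infimum by the quadratic mean over
$I$, and on the last interval by a multiple of $\eps_K$. Hence
\[
\sum_{K\ge N}d_K^2\lesssim(T+N^{-1})\eps_N^2+\|P_{\ge\delta N}F\|^2_{L^2_TH^{-1}}
\lesssim(T+N^{-1})\eps_N^2+N^{-1}b^2 .
\]
It remains to note that $N^{-1}\le N^{-1/3}\eps_N^2$.
\end{proof}

\section{Multi-linear estimates}\label{s:multi}
We use two elementary devices. First, a wave of order $K$ can be \emph{cut into
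pieces}: it is a sum of boundedly many waves whose multipliers are supported in
intervals of length $\delta K$. For each piece we choose a point of that
support and call it the frequency of the piece.

Second, we can \emph{separate variables}. Suppose that a symbol
$m(\xi_1,\dots,\xi_n)$ satisfies $|\partial^jm|\lesssim N^{-|j|}$ within
distance $\sim N$ of a product of intervals of length $\lesssim N$. A Fourier
series expansion shows that on this product
\[
m=\sum_\nu\lambda_\nu\prod_{j=1}^na_{\nu,j}(\xi_j),\qquad
\sum_\nu|\lambda_\nu|\lesssim1,\quad|a_{\nu,j}|\le1 .
\]

The energy does not bound $v$ in $L^3$, so even the cubic terms of
\eqref{eq:v} require an argument.

\begin{theorem}\label{thm:cubic}
There is $T_0>0$, depending only on $g,V,\mathcal C,R$, such that for
$T\le T_0$ and all $N$
\begin{gather}
A\lesssim1,\qquad\sum_{K\ge N}d_K^2\lesssim\eta_N^2\eps_N^2,\label{eq:Ad}\\
\|P_{\ge N}F\|_{L^2_TH^{-1}}+\|P_{\ge N}Z\|_{L^2_TH^{-1}}\lesssim\eps_N.
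\label{eq:FZ}
\end{gather}
\end{theorem}

\begin{proof}
\emph{Decomposition of cubic monomials.} By telescoping,
$v^\pm v^\pm v^\pm$ is a sum over $M$ of three products, each with one factor
$(P_Mv)^\pm$ and two factors among $(P_{<M}v)^\pm$ and $(P_{<2M}v)^\pm$. For
$M\ge2$ we cut the factors into pieces $w_1,w_2,w_3$ with frequencies
$\xi_1,\xi_2,\xi_3$. Let $\Sigma=\pm\xi_1\pm\xi_2\pm\xi_3$, with a minus sign
for each conjugated factor. We write
\[
v^\pm v^\pm v^\pm=B'+B'',
\]
where $B'$ collects the terms with $M=1$ or $|\Sigma|\ge4\delta M$.

A term of $B'$ with $M\ge2$ has spectrum in $\delta M\le|\xi|\le6M$. By
Bernstein's inequality its $L^2$ norm is $\lesssim M\|P_Mv\|_{L^2}$. By almost
orthogonality, $B'$ is controlled in $H^{-1}$.

In a term of $B''$, label the pieces so that $|\xi_1|\ge|\xi_2|\ge|\xi_3|$. Then
$|\xi_1|\ge M$ and $|\xi_1|=|\xi_2|+|\xi_3|+O(\delta M)$. Hence $|\xi_2|\ge M/3$
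and $|\xi_1-\xi_3|\ge M/4$. So $w_2$ is high, the waves $w_1,w_3$ are
transversal, and
\[
\|w_1w_2w_3\|_{L^1}\le\|w_1w_3\|_{L^2}\|\tilde P_Mv\|_{L^2}.
\]
For $M\ge M_0$ we sum by the Cauchy--Schwarz inequality at fixed time and then
use \eqref{eq:trans}. For $M<M_0$ we use $\|w_1w_2w_3\|_{L^1}\lesssim M^{1/2}$.
Let $b=b(T)$ be the sum of $\|B''\|_{L^2_TL^1}$ over all choices of signs. We
have shown that for every dyadic $M_0$
\begin{equation}\label{eq:b}
b\lesssim(TM_0)^{1/2}+A\Big(\sum_{M\ge M_0}d_M^2\Big)^{1/2}.
\end{equation}

\emph{Decomposition of $Z$ and $F$.} By Lemma \ref{lem:control}, a coefficient
times a monomial of degree at most three is the sum of a function controlled in
$H^{-1}$ and a function of size $\lesssim b$ in $L^2_TL^1$. So $Z$ has such a
decomposition. So does $\I(Z)v$, because
$\|\I(f)v\|_{L^1}\lesssim\|f\|_{H^{-1}}$ for all $f$. Finally,
\[
-Wv_x-\tfrac12W_xv=-(Wv)_x+\tfrac12W_xv,
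\]
where $Wv$ is controlled in $L^2$ and $W_xv$ is a cubic polynomial. Thus $F$
satisfies the hypothesis of Lemma \ref{lem:lin}.

\emph{Conclusion.} Insert Lemma \ref{lem:lin} into \eqref{eq:b} with
$M_0\sim T^{-1/2}$. This gives $b\lesssim T^{1/12}(1+b)^2$, and the same holds
on every shorter interval $[0,T']$. Since $v$ is smooth, $b(T)$ is continuous
and tends to zero with $T$. Therefore $b\le1$ for $T\le T_0$, if $T_0$ is small.
Now \eqref{eq:Ad} follows from Lemma \ref{lem:lin}, and \eqref{eq:FZ} from
Lemma \ref{lem:control}(1).
\end{proof}

\begin{theorem}\label{thm:quartic}
Let $0\le t\le T\le T_0$, let $N\ge2$, and let $c$ be a coefficient. Let
$\Pi=w_1^\pm w_2^\pm w_3^\pm w_4^\pm$, where $w_j=a_j(D)v$ and $|a_j|\le1$. Let
$\Pi^\lo$ be the same product with each $w_j$ replaced by $P_{<64N}w_j$.
\begin{enumerate}
\item If some $a_j$ is supported in $|\xi|\le4N$, then
\[
\Big|\int_0^t\!\!\int_\T c\,(\Pi-\Pi^\lo)\Big|\lesssim\eta_N\eps_N^2 .
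\]
\item If $\Pi=w_1w_2w_3\overline{w_4}$, some $a_j$ is supported in
$|\xi|\ge N/2$, and $c\in\{c_1,c_2\}$, then
\[
\Big|\int_0^t\!\!\int_\T c\,\Pi^\lo\Big|\lesssim\eta_N\eps_N^2 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By telescoping, $\Pi-\Pi^\lo$ is a sum over $K\ge64N$ of four products of waves
of order $K$, each having a factor with multiplier supported in $|\xi|\ge K$.
In (2), $\Pi^\lo$ is such a product with $K=N/2$. Cut the factors into pieces,
again called $w_j$, with frequencies $\xi_j$, and let $\Sigma=\sum\pm\xi_j$ as
before.

\emph{Case 1: $|\Sigma|\ge5\delta K$.} The product has spectrum in
$|\xi|\ge\delta K$, so we may replace $c$ by $P_{\ge\delta K}c$. By Lemma
\ref{lem:control}(3) this has $L^2$ norm $\lesssim K^{-1}\eps_K$. We put the
factor with spectrum in $|\xi|\ge K$ in $L^\infty_TL^2$ and apply \eqref{eq:l4}
to the other three. The contribution is
\[
\lesssim K^{-1}\eps_K^2(K\log2K)^{3/4}\lesssim K^{-1/5}\eps_N^2 .
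\]

\emph{Case 2: the pieces form two transversal pairs.} By \eqref{eq:trans} the
contribution is $\lesssim d_K^2$.

By \eqref{eq:Ad}, the sum of these bounds over $K\ge N/2$ is
$\lesssim\eta_N\eps_N^2$.

\emph{Case 3: neither case occurs.} Arrange the $\xi_j$ in increasing order,
and pair the first with the third and the second with the fourth. One of these
pairs is not transversal, so three of the $\xi_j$ equal $\xi+O(\delta K)$ for
some $\xi$. Since $\Sigma=O(\delta K)$, the fourth is $\pm\xi$ or $\pm3\xi$ up
to $O(\delta K)$. As $\max|\xi_j|\ge K$, all $|\xi_j|$ exceed $K/4$. In (1) this
is impossible, because $4N\le K/16$. So (1) is proved.

In (2) we have $K=N/2$ and $\Sigma=\xi_1+\xi_2+\xi_3-\xi_4$. Up to errors
$O(\delta K)$ and the order of the first three entries, the frequencies are
$(\xi,\xi,\xi,3\xi)$ or $(\xi,\xi,-\xi,\xi)$. All four pieces are high and two
of them are transversal. Moreover, the function
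\[
\Phi(n)=n_1^2+n_2^2+n_3^2-n_4^2
\]
satisfies $|\Phi|\sim N^2$ whenever $|n_j-\xi_j|\le2\delta K$ for all $j$. Let
$\tilde\Pi(w_1,\dots,w_4)$ be obtained from $w_1w_2w_3\overline{w_4}$ by
inserting the symbol $1/\Phi$, and put $F_j=(\partial_t-i\partial_x^2)w_j$. Then
\[
\partial_t\tilde\Pi=-iw_1w_2w_3\overline{w_4}+\sum_{j=1}^4\tilde\Pi_j,
\]
where $\tilde\Pi_j$ has $F_j$ in place of $w_j$. Consequently
\[
\Big|\int_0^t\!\!\int c\,w_1w_2w_3\overline{w_4}\Big|
\lesssim\|\tilde\Pi\|_{L^\infty_TL^1}+\sum_j\|\tilde\Pi_j\|_{L^1_TL^1}
+N\|c_t\|_{L^2_TH^{-1}}\|\tilde\Pi\|_{L^2_TL^2}.
\]
After separating variables in $N^2/\Phi$, we may treat $\tilde\Pi$ and
$\tilde\Pi_j$ as $N^{-2}$ times ordinary products. Each piece is
$\lesssim\eps_N$ in $L^2$ and $\lesssim N^{1/2}\eps_N$ in $L^\infty$. So the
first term is $\lesssim N^{-1}\eps_N^2$. By \eqref{eq:FZ},
$\|F_j\|_{L^1_TL^2}\lesssim T^{1/2}N$, so the second is
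$\lesssim T^{1/2}\eps_N^2$. In the third, $\|c_t\|_{L^2_TH^{-1}}\lesssim1$ by
\eqref{eq:ct} and \eqref{eq:FZ}. Using \eqref{eq:trans} for the transversal
pair and the $L^\infty$ bound for the other two pieces, we bound it by
$d_K\eps_N^2\lesssim\eta_N\eps_N^2$.
\end{proof}

\section{A priori bounds for the gauge equivalent equation}\label{s:apriori}

\begin{theorem}\label{thm:apriori}
There is $T_1\in(0,T_0]$, depending only on $g,V,\mathcal C,R$, such that for
$T\le T_1$ and all $N$
\begin{equation}\label{eq:apriori}
\eps_N\lesssim[v(0)]_N+N^{-1/3}.
\end{equation}
Moreover, $\|v\|_{L^\infty_TH^2}$ is bounded in terms of $\|v(0)\|_{H^2}$,
uniformly in $T\le T_1$.
\end{theorem}

\begin{proof}[Proof of \eqref{eq:apriori}]
Let $\chi$ be smooth and even, with $0\le\chi\le1$, $\chi=0$ on
$[-\frac12,\frac12]$ and $\chi=1$ outside $(-1,1)$. Put $\chi_N=\chi(\cdot/N)$,
$N\ge2$. Since $W$ and $U$ are real, \eqref{eq:v} gives
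\begin{equation}\label{eq:flux}
\frac d{dt}\langle\chi_N(D)v,v\rangle=-\int W_xQ_1+\int UQ_2
+2\langle c_4v+c_5\overline v,\chi_N(D)v\rangle .
\end{equation}
Here
$Q_j=\sum_{\xi,\xi'}q_j(\xi,\xi')\hat v(\xi)\overline{\hat v(\xi')}e^{i(\xi-\xi')x}$,
where $v=\sum\hat v(\xi)e^{i\xi x}$, and
\[
q_1=\frac{\xi+\xi'}2\cdot\frac{\chi_N(\xi)-\chi_N(\xi')}{\xi-\xi'},\qquad
q_2=-i\big(\chi_N(\xi)-\chi_N(\xi')\big).
\]
Difference quotients are extended smoothly to the diagonal. Both $Q_j$ are real.

The symbols vanish if $|\xi|,|\xi'|<N/2$, and on $|\xi|,|\xi'|<4N$ we can
separate variables. For $|\xi|\ge4N$ they vanish unless $|\xi'|\le N$. There
$q_2$ is already a product, and $q_1$ is separated by expanding in powers of
$\xi'/\xi$. The region $|\xi'|\ge4N$ is symmetric. Hence
\begin{equation}\label{eq:Q}
Q_j=\sum_\nu\lambda_\nu\,a_\nu(D)v\,\overline{a'_\nu(D)v},\qquad
\sum_\nu|\lambda_\nu|\lesssim1,\quad|a_\nu|,|a_\nu'|\le1 .
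\end{equation}
For each $\nu$, one of $a_\nu,a_\nu'$ is supported in $|\xi|\ge N/2$, and one
is supported in $|\xi|\le4N$. We show that the integral of \eqref{eq:flux} over
$[0,t]$ is $\lesssim\eta_N\eps_N^2$.

\emph{Quadratic terms.} We have $W_x=c+\Real(c_1v^2)$ with a coefficient $c$. By
\eqref{eq:Q} and Lemma \ref{lem:control}(3), both $\int cQ_1$ and the last term
of \eqref{eq:flux} are $\lesssim\eps_N^2$. They contribute $T\eps_N^2$.

\emph{The terms with $c_1v^2$ and $c_2v^2$.} By \eqref{eq:Q}, both parts of
Theorem \ref{thm:quartic} apply to them.

\emph{The terms with $c_3|v|^2$ and $\I(Z)$.} Let $w=(1-\chi_N(D))v$ and
$v^\lo=P_{<64N}v$. Then
\[
Q_2=2\Imag(v\overline w)=Q_2^\lo+\sum_{K\ge64N}2\Imag(P_Kv\,\overline w),
\qquad Q_2^\lo:=2\Imag(v^\lo\overline w).
\]
Theorem \ref{thm:quartic}(1) allows us to replace $c_3|v|^2Q_2$ by
$c_3|v^\lo|^2Q_2^\lo$. The $K$-th term of the sum has spectrum in $|\xi|\sim K$,
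and its norm in $L^2_TL^2$ is $\lesssim d_K$ by \eqref{eq:trans}. By almost
orthogonality, \eqref{eq:Ad} and \eqref{eq:FZ}, the integral of the sum against
$\I(Z)$ is $\lesssim\eta_N\eps_N^2$. It remains to estimate
\[
\int_0^t\!\!\int f\,Q_2^\lo,\qquad f=c_3|v^\lo|^2+P_{<128N}\I(Z).
\]
We have $Q_2^\lo=N^{-1}\partial_xQ_3$, where $Q_3$ has the symbol
$-N(\chi_N(\xi)-\chi_N(\xi'))/(\xi-\xi')$, restricted to $|\xi|,|\xi'|<64N$.
Separating variables, we write $Q_3$ as in \eqref{eq:Q} with waves of order $N$,
one of which is high. So \eqref{eq:half} yields
\[
\Big|\int_0^t\!\!\int f\,Q_2^\lo\Big|\lesssim N^{-1/2}d_N\|f\|_{L^2_TH^{1/2}}.
\]
Telescoping $|v^\lo|^2$ and using \eqref{eq:half}, \eqref{eq:Ad} and
\eqref{eq:slow}, we get
\[
\||v^\lo|^2\|_{L^2_TH^{1/2}}\lesssim1+\sum_{2\le M<64N}M^{1/2}d_M
\lesssim N^{1/2}\eps_N .
\]
Multiplication by $c_3$ is bounded on $H^{1/2}$. By \eqref{eq:FZ} and
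\eqref{eq:slow}, the same bound holds for $P_{<128N}\I(Z)$. The contribution is
therefore $\lesssim d_N\eps_N\lesssim\eta_N\eps_N^2$.

\emph{Conclusion.} We have proved that for all $K\ge2$
\[
\|P_{\ge K}v\|^2_{L^\infty_TL^2}\le\|P_{\ge K/2}v(0)\|_{L^2}^2+C\eta_K\eps_K^2 .
\]
Fix $N_0\ge2$. For $N_0\le K\le N$ we multiply by $(K/N)^{2/3}$ and use
$(K/N)^{1/3}\eps_K\le\eps_N$. For $K<N_0$ we use $\|v\|_{L^2}\lesssim1$. This gives
\[
\eps_N^2\lesssim[v(0)]_N^2+(N_0/N)^{2/3}+(T^{1/2}+N_0^{-1/6})\eps_N^2 .
\]
For $N_0$ large and $T_1$ small the last term is absorbed by the left side.
\end{proof}

\begin{proof}[Persistence of regularity]
By \eqref{eq:Ad} and \eqref{eq:apriori},
$d_K\lesssim K^{-1/3}(1+\|v(0)\|_{H^1})$. Since $\frac13>\frac14$, we can sum
\eqref{eq:l2} over $K$ and obtain
\begin{equation}\label{eq:l2linf}
\|v\|_{L^2_TL^\infty}\lesssim1+\|v(0)\|_{H^1}.
\end{equation}
Let $\Lambda=1+\|v\|_{L^\infty}$. By \eqref{eq:v}, \eqref{eq:coef} and
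$|\mu(Z)|\lesssim\Lambda$,
\[
|F_{xx}+Wv_{xxx}-i\I(Z)v_{xx}|\lesssim
\Lambda^2|v_{xx}|+\Lambda|v_x|^2+\Lambda^3|v_x|+\Lambda^4|v| .
\]
We have $\|v_x\|_{L^4}^2\lesssim\Lambda\|v_{xx}\|_{L^2}$,
$\|v_x\|_{L^2}\lesssim\|v\|_{H^2}^{1/2}$ and
$\Lambda\lesssim1+\|v\|_{H^2}^{1/4}$. So the right side has $L^2$ norm
$\lesssim\Lambda^2(1+\|v\|_{H^2})$. As $\I(Z)$ and $W$ are real and
$|W_x|\lesssim\Lambda^2$, it follows that
\[
\frac d{dt}\|v_{xx}\|_{L^2}^2\lesssim\Lambda^2(1+\|v_{xx}\|_{L^2}^2).
\]
Gronwall's inequality and \eqref{eq:l2linf} complete the proof.
\end{proof}

\section{Proof of the main results}\label{s:proof}
It suffices to consider positive times, since $\overline{u(-t)}$ solves an
equation of the form \eqref{eq:main} with reflected $\Omega$, $g$ and $V$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Uniform bounds.} Choose compact sets $\mathcal C_1,\mathcal C_2\subset\Omega$
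with $\mathcal C\subset\operatorname{int}\mathcal C_1$ and
$\mathcal C_1\subset\operatorname{int}\mathcal C_2$. Consider a smooth datum with
values in $\mathcal C_1$ whose derivative has $L^2$ norm at most $R+1$. By
Lemmas \ref{lem:local} and \ref{lem:stab} it has a unique maximal smooth
solution $u$, defined on $[0,T^*)$. As long as $u$ takes values in
$\mathcal C_2$, energy conservation gives $\|u_x\|_{L^2}\le R_2$, with $R_2$
independent of the datum. The equation then bounds $u_t$ in $H^{-1}$, and by
interpolation
\[
\|u(t)-u(0)\|_{L^\infty}\lesssim
\|u(t)-u(0)\|_{H^{-1}}^{1/4}\|u(t)-u(0)\|_{H^1}^{3/4}\lesssim t^{1/4}.
\]
Hence $u$ stays in $\mathcal C_2$ for $t<\min(T,T^*)$, with $T>0$ independent of
the datum. Since $\tau\sim t$, we may decrease $T$ so that Theorem
\ref{thm:apriori}, for $\mathcal C_2$ and $R_2$, applies on $[0,T']$ for every
$T'<\min(T,T^*)$. By Lemma \ref{lem:equiv}, $\|u(t)\|_{H^3}$ stays bounded. So
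$T^*>T$ by Lemma \ref{lem:local}, and \eqref{eq:tail} holds for $u$.

\emph{Existence.} Let $u_0^{(n)}\to u_0$ in $H^1$ be smooth. For large $n$ the
above applies, and $[\partial_xu_0^{(n)}]_N\to0$ as $N\to\infty$, uniformly in
$n$. By \eqref{eq:tail}, all $u^{(n)}(t)$ lie in one compact subset of $H^1$.
The $u^{(n)}$ are uniformly Lipschitz in $t$ with values in $H^{-1}$, hence
equicontinuous with values in $H^1$. By the Arzel\`a--Ascoli theorem they are
relatively compact in $C([0,T],H^1)$. The maps $H$ and $H'$ are continuous from
$H^1(\T,\Omega)$ to $\R$ and to $H^{-1}$. So every subsequential limit is a
solution and satisfies \eqref{eq:tail}. This proves (1) and (2).

\emph{Continuation.} We restart the solution repeatedly. Each time we take a
step of at least half the supremum of the lengths $T\le1$ which (1) provides
for the current datum. If the values stay in a compact subset of $\Omega$, then
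energy conservation bounds $\|u_x\|_{L^2}$, so the steps are bounded below.
This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Exhaust $J$ by increasing compact intervals $J_n\ni0$. Let $\mathcal U_n$ be the
set of data in $\mathcal U$ having a neighborhood with the following property:
any two solutions starting in it differ by at most $1/n$ in $H^1$ at all times
in $J_n$ at which both exist. The set $\mathcal U_n$ is open, and by Lemma
\ref{lem:stab} it contains all smooth data in $\mathcal U$. By Baire's theorem
$\bigcap_n\mathcal U_n$ is a dense $G_\delta$ set, and its elements have the
asserted properties.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:qls} and \ref{cor:ek}]
A solution belongs to $C(J,H^1)\cap C^1(J,H^{-1})$, and mollification in $x$
shows that the chain rule holds in this class. In both models $H$ is invariant
under phase rotations, so
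$\frac d{dt}\|u\|_{L^2}^2=2\langle H'(u),iu\rangle=0$. By Theorem
\ref{thm:main}(3) it suffices to confine the values of $u$.

For \eqref{eq:qls}, with constants depending on the mass,
\begin{gather*}
\int f(|u|^2)\le C\big(1+\|u\|_{L^\infty}^{2(q-1)}\big),\\
\|u\|_{L^\infty}^2\lesssim1+\|u_x\|_{L^2},\qquad
\|u\|_{L^\infty}^3\lesssim1+\|\partial_x|u|^2\|_{L^2}.
\end{gather*}
Under either assumption on $q$, the potential term is absorbed by the gradient
terms of $H$. Hence $u$ is bounded.

For \eqref{eq:ek} we take $u_0=\sqrt{2\rho_0}\exp(i\I(w_0))$ and write
$u=\sqrt{2\rho}\exp(i\varphi)$ with $\varphi$ continuous and periodic. Test
\eqref{eq:main} with $i\phi u$ and with $\phi u/|u|^2$, for smooth real $\phi$.
This gives
\[
\rho_t=-(\rho\varphi_x)_x,\qquad
\varphi_t=-\tfrac12\varphi_x^2-e'(\rho)+(\kappa\rho_x)_x-\tfrac12\kappa'\rho_x^2,
\]
so $(\rho,\varphi_x)$ solves \eqref{eq:ek}. At each time $\rho$ attains its mean
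$m$. If it also attains the value $s$, then integration over the two arcs
between these points gives
\[
E\ge\int_\T\sqrt{2\kappa e}\,|\rho_x|\,dx
\ge2\Big|\int_m^s\sqrt{2\kappa e}\,d\rho\Big|.
\]
By \eqref{eq:threshold}, $s$ lies in a fixed compact subset of $(0,\infty)$.
\end{proof}

\appendix
\section{Smooth local solutions}
\begin{lemma}\label{lem:local}
A smooth datum with values in a compact set $\mathcal C\subset\Omega$ has a
smooth solution on a time interval whose length depends only on $\mathcal C$
and an upper bound for $\|u_0\|_{H^3}$.
\end{lemma}

\begin{proof}
For $0<\nu\le1$ replace $\mathsf J\nabla_xu_x$ in \eqref{eq:geo} by
$(\nu+\mathsf J)\nabla_xu_x$. The principal coefficient has eigenvalues
$r^2(\nu\pm i)$, so the system is parabolic in the sense of Petrowski. It
therefore has a smooth local solution, which continues while its values stay in
a compact set and its Sobolev norms stay bounded
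\cite[Chapter 15, Section 8]{Tay}.

The operator $L=\nabla_xr^2\nabla_x$ is symmetric and nonpositive, and
$\nabla_tz=(\nu+i)Lz+\nabla_zY$. Hence
\[
\frac d{dt}\|L^nz\|_{L^2}^2\le2\|E_n\|_{L^2}\|L^nz\|_{L^2},\qquad
E_n=[\nabla_t,L^n]z+L^n\nabla_zY .
\]
With $\varkappa=k\Imag(\overline z\dot u)$ we have
\[
[\nabla_t,L]f=\nabla_x\big((r^2)_t\nabla_xf\big)+ir^2\varkappa\nabla_xf
+\nabla_x(ir^2\varkappa f).
\]
Both $(r^2)_t$ and $\varkappa$ contain at most one derivative of $z$. So $E_n$
is a sum of monomials in $z,\overline z$ and their derivatives, multiplied by
smooth functions of $u$, with at most $2n+1$ derivatives in total and at most
$2n$ on any one factor. While $u$ stays in a compact neighborhood of
$\mathcal C$, Moser's product estimate gives, uniformly in $\nu$,
\[
\|E_n\|_{L^2}\le C_n(\|z\|_{W^{1,\infty}})(1+\|z\|_{H^{2n}}).
\]
For $n\ge1$ the monomials in $L^nz-r^{2n}\partial_x^{2n}z$ contain at most
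$2n-1$ derivatives, so
$\|z\|_{H^{2n}}\le C_n(\|z\|_{L^\infty})(1+\|L^nz\|_{L^2})$. Moreover
$Lz=r^2z_{xx}+O(|z||z_x|+|z|^3)$, so by interpolation $\|z\|_{H^2}$ is bounded
in terms of $\|z\|_{L^2}+\|Lz\|_{L^2}$.

The cases $n=0,1$ thus bound $\|z\|_{H^2}$ and $\|u_t\|_{L^\infty}$ on an
interval as in the statement, on which $u$ stays near $\mathcal C$. Gronwall's
inequality bounds all higher norms there. As $\nu\to0$, a subsequence converges
to a smooth solution of \eqref{eq:geo}. It conserves $H$ because
$\langle H'(u),u_t\rangle=\langle iu_t,u_t\rangle=0$.
\end{proof}

\section{The relative energy estimate}
\begin{lemma}\label{lem:stab}
Let $\tilde u$ be a smooth solution on a compact interval $J\ni0$. There are
$\delta_0,C>0$ such that every solution $u$ with
$\|u(0)-\tilde u(0)\|_{H^1}\le\delta_0$ satisfies
\[
\|u(t)-\tilde u(t)\|_{H^1}\le C\|u(0)-\tilde u(0)\|_{H^1}
\]
for all $t\in J$ at which it is defined.
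\end{lemma}

\begin{proof}
The functional $H$ is smooth on $H^1(\T,\Omega)$. As $g$ is positive definite
and $\tilde u$ is smooth,
$\langle H''(\tilde u)f,f\rangle\ge C^{-1}\|f_x\|_{L^2}^2-C\|f\|_{L^2}^2$. Let
$f=u-\tilde u$. For a large constant $\lambda$, and while $\|f\|_{H^1}$ is small,
\[
\mathcal R:=H(u)-H(\tilde u)-\langle H'(\tilde u),f\rangle+\lambda\|f\|_{L^2}^2
\sim\|f\|_{H^1}^2 .
\]
Both energies are constant, $H'(\tilde u)=i\tilde u_t$, and
$if_t=H'(u)-H'(\tilde u)$. Therefore
\[
\frac{d\mathcal R}{dt}
=\langle H'(u)-H'(\tilde u)-H''(\tilde u)f,\tilde u_t\rangle
+2\lambda\langle H'(u)-H'(\tilde u),if\rangle=O(\|f\|_{H^1}^2).
\]
The claim follows from Gronwall's inequality and the continuity of
$\|f(t)\|_{H^1}$.
\end{proof}

\end{document}
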